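# On the large order behavior of $\phi^4$ perturbation theory in two and three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\sum(-g)^na_n$ be the renormalized perturbation series for the pressure of the massive $N$-component $\phi^4$ field on $\mathbb R^d$, $d=2$ or $3$. We prove Lipatov's formula
$$a_n=c_*\,A^{-n}\,\Gamma\Bigl(n+\frac{d+N-1}{2}\Bigr)(1+o(1))$$
with explicit constants, together with the corresponding formulas for the connected Schwinger functions and for the renormalization group functions $\beta$ and $\eta$. Earlier rigorous work identified only $A$. The proof adapts the degenerate Laplace analysis of S. Cambronero, J. Ramírez and B. Rider [9].

## 1. Introduction

We study the perturbation series of the Euclidean field $\phi:\mathbb R^d\to\mathbb R^N$, $d\in\{2,3\}$, $N\ge1$, with action
$$\int \tfrac12|\nabla\phi|^2+\tfrac12|\phi|^2+\tfrac g4:\!|\phi|^4\!:.$$
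Let $G$ be the kernel of $(1-\Delta)^{-1}$. A *graph* is a term in Wick's expansion of
$$\phi_1(y_1)\cdots\phi_1(y_{2r})\prod_{i=1}^n\sum_{a,b}:\!\phi_a^2\phi_b^2\!:(x_i).$$
It consists of a choice of the indices and a pairing of the factors (legs) into lines, each joining equal components at different vertices. The coefficient of $(-g)^n$ in the connected $2r$-point function is
$$S_{n,r}(y)=\frac1{4^nn!}\sum_{\text{connected graphs}}\int\prod_{\text{lines }uv}G(u-v)\,dx_1\cdots dx_n.\tag{1.1}$$
The pressure coefficient $a_n$ is the same sum with $r=0$ and $x_1$ held at $0$. For $d=3$ the mass must be renormalized. This replaces the factor $G^3$ of every triple line by the distribution $R$ with
$$\hat R(p)=\mu_0+\int G(x)^3(\cos p\cdot x-1)\,dx .$$
Here $\mu_0$ is any fixed real number.

The behavior of (1.1) for large $n$ is governed by the *instanton* $Q$, the positive radial decaying solution of $-\Delta Q+Q=Q^3$. Write $\|f\|^2=\langle f,f\rangle=\int|\nabla f|^2+|f|^2$ and
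$$A=\tfrac14\int Q^4=\tfrac14\|Q\|^2,\qquad \nu=d+N-1.$$
We use the following classical facts [16, 20, 23].

**(Q1)** $Q$ is unique and smooth, and it decays exponentially with all its derivatives. One has $\frac14\int f^4\le\|f\|^4/16A$. Any sequence $f\ge0$ with $\|f\|^2\to4A$ and $\frac14\int f^4\to A$ converges to $Q$ in $H^1$ after translations.

**(Q2)** The operator $-\Delta+1-3Q^2$ has one negative eigenvalue, and its kernel is spanned by the $\partial_iQ$. Hence the positive Hilbert–Schmidt operator $QGQ$ has the simple eigenvalue $1$, the $d$-fold eigenvalue $1/3$, and no other spectrum in $[1/3,\infty)$.

With $\mathcal D(z)=\det_2(1-zQGQ)$, put
$$D_L=\lim_{z\to3}\frac{|\mathcal D(z)|}{|1-z/3|^{d}},\qquad D_T=\lim_{z\to1}\frac{\mathcal D(z)}{1-z},$$
and, with $|S^0|=2$,
$$c_*=\frac{|S^{N-1}|}{2\pi}\Bigl(\frac{\|\partial_1Q\|^2}{2\pi A}\Bigr)^{d/2}\Bigl(\frac2\pi\Bigr)^{(N-1)/2}\bigl(D_LD_T^{N-1}\bigr)^{-1/2}.\tag{1.2}$$
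Finally let
$$\mathcal S_r(y)=\frac{1\cdot3\cdots(2r-1)}{N(N+2)\cdots(N+2r-2)}\int\prod_{j=1}^{2r}Q(y_j-a)\,da .$$
The fraction is the mean of $\theta_1^{2r}$ over $S^{N-1}$. In integrals over $y$ we always fix $y_1=0$, and $|y|=\max_j|y_j|$.

**Theorem 1.1.** *For $d\in\{2,3\}$ and $N\ge1$, as $n\to\infty$,*
$$a_n=c_*A^{-n}\,\Gamma(n+\nu/2)\,(1+o(1)).$$
*Moreover, for every $r\ge1$ and $k\ge0$,*
$$\int(1+|y|)^k\,\Bigl|\frac{S_{n,r}(y)}{c_*A^{-n-r}\,\Gamma(n+r+\nu/2)}-\mathcal S_r(y)\Bigr|\,dy\to0 .$$

In particular the Fourier transforms converge uniformly, with all derivatives. This gives access to the series used to compute critical exponents. Let $\hat S_2$ and $\hat S_4$ be the Fourier transforms of the connected two- and four-point functions. Define formal series in $g$ by
$$\hat S_2(p)=\frac{Z}{m_R^2+p^2+O(p^4)},\qquad g_R=-\frac{m_R^d\,\hat S_4(0)}{6\,\hat S_2(0)^2},\qquad u=g\,m_R^{d-4}.$$
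The Callan–Symanzik functions are
$$\beta=-(4-d)\,u\frac{dg_R}{du}=\sum\beta_ng_R^n,\qquad \eta=-(4-d)\,u\frac{d\log Z}{du}=\sum\eta_ng_R^n .$$

**Theorem 1.2.** *With $\gamma=(N+8)\int G^2$,*
$$\beta_n=\frac{(4-d)\,c_*e^{-\gamma A}}{2N(N+2)A^2}\Bigl(\int Q\Bigr)^4(-A)^{-n}\,\Gamma(n+3+\nu/2)\,(1+o(1)),$$
$$\eta_n=\frac{(4-d)\,c_*e^{-\gamma A}}{NdA}\Bigl(\int Q\Bigr)\Bigl(\int|x|^2Q^3\Bigr)(-A)^{-n}\,\Gamma(n+2+\nu/2)\,(1+o(1)).$$

Formulas of this kind were derived by formal steepest descent by Lipatov [21] and by Brézin, Le Guillou and Zinn-Justin [7]. For $d=2,3$ they are due to Brézin and Parisi [8]. They are an input to the Borel resummation of critical exponents [18], and the formal calculation remains in use; see [10, Appendix A]. For $d=1$ the formula is that of Bender and Wu [3], proved by Harrell and Simon [14] with differential equations. As a check, (1.2) at $d=N=1$ equals $e^{-3}\sqrt{6/\pi^3}$, which is their constant with the factor $e^{-3}$ produced by Wick ordering.

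For fields, the rigorous results known to us stop at the exponential scale. Spencer [22] treated lattice models. Breen [6] for $d=2$, and Magnen and Rivasseau [19] for $d=3$, proved that the Borel transform has radius of convergence $A$. Feldman and Rivasseau [12] showed that for $d=3$ it is singular at $-A$. These results leave a factor $e^{o(n)}$ undetermined. Theorem 1.1 determines it, and shows that the Borel transform of the pressure is asymptotic to $c_*\Gamma(\nu/2)(1+z/A)^{-\nu/2}$ as $z\downarrow-A$.

The power of $n$ comes from the $\nu$-dimensional family of translated and rotated instantons. We treat this degeneracy by the method which Cambronero, Ramírez and Rider [9] used for the ground state density of a random Hill's operator. One chooses an explicit approximate extremal and uses a Rice formula to condition the field to be orthogonal to its zero modes. One then shifts by Cameron–Martin and evaluates the remaining Gaussian integral. General theorems such as [11] do not apply, because our functional changes with $n$.

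Two further steps are needed. The series (1.1) is a sum over connected graphs in infinite volume, and for $d=3$ it is renormalized, so that its terms have both signs. We must pass from it to a cut-off integral with *relative* error $o(1)$. The comparison with a torus through positivity goes back to [22, 6], and the separation of high momenta to [19]. What makes the sharp result possible is a window $\sqrt n\ll\kappa\ll n$ for the ultraviolet cutoff. Above $\sqrt n$, a typical graph has no line shorter than $1/\kappa$. Below $n$, the fluctuation field is uniformly small compared with the instanton.

Section 2 introduces the cut-off integral and bounds it at the exponential scale. Section 3 removes the degeneracy. The Gaussian correction is computed in Section 4, and the terms beyond it are controlled in Section 5. Section 6 removes the cutoffs, and Section 7 deduces the two theorems. Section 8 is an appendix on the Rice formula and on factorially divergent series.

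## 2. Leading order asymptotics

### 2.1 The cut-off integral

Throughout,
$$\kappa=n^{2/3},\qquad \ell=\log^2n,\qquad L=\log^3n,\qquad t=\sqrt{n/A},$$
and $n$ is large. Constants $C,c>0$ depend neither on $n$ nor on summation indices. The letter $K$ stands for a fixed power of $\log n$. All three may change from line to line. We write $O(n^{-\infty})$ for a quantity smaller than every power of $1/n$.

Fix a smooth radial bump $J_0\ge0$ supported in $|x|\le1/2$. Let $J$ be the multiple of $J_0(\kappa x)$ with $\int J(x)e^{x_1}dx=1$, and write $\tilde f=J*f$. Then $1-C\kappa^{-2}\le\int J\le1$ and $\|\tilde f-f\|_{H^s}\le C\kappa^{-2}\|f\|_{H^{s+2}}$. Split
$$G=G_<+G_>,\qquad G_<=J*J*G .$$
The normalization of $J$ is chosen for the mean value property of $1-\Delta$. It gives $J*G\le G$, with equality for $|x|\ge1/2\kappa$. Therefore
$$0\le G_<\le\min(G,C\kappa),\qquad 0\le G_>(x)\le C\kappa^{d-2}(\kappa|x|)^{-\sigma}1_{\{|x|\le1/\kappa\}},\tag{2.1}$$
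where $\sigma=1$ for $d=3$. For $d=2$ the singularity is logarithmic and we take $\sigma=1/2$.

Let $\mathbb T=(\mathbb R/L\mathbb Z)^d$ and $H=H^1(\mathbb T;\mathbb R^N)$. Let $X$ be the centered Gaussian field with Cameron–Martin space $H$. From now on $\phi=\tilde X$. Its components have covariance $G_<^{\rm per}$, the periodization of $G_<$, and Wick products refer to this covariance. Put
$$V_\psi(X)=\frac14\int_{\mathbb T}\psi:\!|\phi|^4\!:,\qquad V=V_1,\qquad M_n=E\,V^n .$$
Completing the square gives
$$V\ge-K\kappa^2.\tag{2.2}$$

### 2.2 The rate function

Scaling $X$ by $t$ in $M_n$ leads to
$$I(f)=\tfrac12\|f\|^2-A\log\frac{P(f)}A,\qquad P(f)=\frac14\int_{\mathbb T}|\tilde f|^4 .$$
As in [9], we work with a substitute for the exact minimizers. Let $q$ be $Q$ times a smooth radial cutoff falling from $1$ to $0$ on $\ell-1\le|x|\le\ell$. For $z=(a,\theta)\in\mathcal M=\mathbb T\times S^{N-1}$ put $q_z=\theta\,q(\cdot-a)$. Let $o=(0,(1,0,\dots,0))$, and write $q$ also for $q_o$. The equation for $Q$ gives
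$$\|q\|^2=4A+O(n^{-\infty}),\qquad P(q)=A+O(\kappa^{-2}),\qquad \|J*\tilde q^3-(1-\Delta)q\|=O(\kappa^{-2}).\tag{2.3}$$

**Lemma 2.1.** *Uniformly in $f\in H$, $P(f)\le(1+o(1))\|f\|^4/16A$. For each $\delta>0$ there is $c>0$ such that, for large $n$, $I(f)\ge2A+c$ whenever $\min_z\|f-q_z\|\ge\delta$.*

**Proof.** By averaging, some fundamental cube has a boundary layer of width one carrying at most $C\|f\|^2/L$ of $\|f\|^2$. Cutting off there gives a function $f'$ supported in the cube with $\|f-f'\|\le C\|f\|/\sqrt L$. Regard $f'$ as a function on $\mathbb R^d$. Since $P(f)\le\frac14\int|f|^4$, the first claim follows from (Q1) applied to $|f'|$.

Consequently $I(f)\ge x/2-2A\log(x/4A)-o(1)$ with $x=\|f\|^2$. This function of $x$ has the unique minimum $2A$, at $x=4A$. So along any sequence with $I(f)\to2A$ we have $\|f'\|^2\to4A$ and $\frac14\int|f'|^4\to A$. By (Q1), $|f'|\to Q$ after translations. A weak limit point $F$ of $f'$ then has $|F|=Q$ and
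$$\|Q\|^2\ge\|F\|^2=\|Q\|^2+\int Q^2|\nabla(F/Q)|^2 .$$
Thus $F=\theta Q$ with $\theta$ constant, and the convergence is strong. Hence $\min_z\|f-q_z\|\to0$. ∎

Let $e_1,\dots,e_\nu$ be the derivatives of $q_z$ at $o$. These are $-\partial_iq$ in the first component and $q$ in each of the other components. They are orthogonal to one another and to $q_o$. Let $H_0$ be their orthogonal complement, and let
$$\xi=X-\sum_\alpha\langle X,e_\alpha\rangle e_\alpha/\|e_\alpha\|^2$$
be the Gaussian field with Cameron–Martin space $H_0$.

### 2.3 Large deviations

Write $\|\cdot\|_{-1}$ for the $H^{-1}$ norm. Call $Y\in H^{-1}$ *tame* if
$$\|Y\|_{-1}\le K_0,\qquad\|\tilde Y\|_\infty\le K_0\sqrt\kappa,\qquad\|\!:\!\tilde Y_{a_1}\cdots\tilde Y_{a_k}\!:\!\|_{-1}\le K_0\kappa^{(k-2)/2}\quad(k=2,3,4),$$
where $K_0$ is a large power of $\log n$. The following use of Gaussian isoperimetry is modeled on [17, 13].

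**Lemma 2.2.** *(a) One can write $X=Y+h$ with $Y$ tame and $h\in H$, where $\rho=\|h\|$ satisfies $\mathbb P(\rho>x)\le e^{-x^2/2}$. The same holds for $\xi$, with $h\in H_0$.*

*(b) For tame $Y$, $f\in H$ and $\|\psi\|_{C^1}\le C$,*
$$\Bigl|V_\psi(Y+f)-\frac14\int\psi|\tilde f|^4\Bigr|\le K\bigl(\sqrt\kappa\,\|f\|^3+\kappa\|f\|^2+\kappa\bigr).\tag{2.4}$$

**Proof.** A Wick monomial of degree $k$ in $\phi$ has mean square $H^{-1}$ norm at most $CL^d\int G^{\rm per}(G_<^{\rm per})^k$. By (2.1) this is at most $K\kappa^{k-2}$ for $k=2,3,4$. Also $E\|X\|_{-1}^2\le K$. Since $\phi$ has variance $O(\kappa)$ and $\nabla\phi$ has polynomially bounded variance, $E\|\phi\|_\infty\le K\sqrt\kappa$. So $X$ is tame with probability at least $3/4$.

Adding a bounded combination of the $e_\alpha$ changes these bounds only by a constant factor, by the binomial formula for Wick products. After enlarging $K_0$, then, $\xi$ is tame with probability at least $1/2$.

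Tame fields form a closed set, and balls of $H$ are compact in $H^{-1}$. Hence the least possible $\|h\|$ is attained and measurable. Borell's inequality [4] states that a set of Gaussian measure at least $1/2$, enlarged by the Cameron–Martin ball of radius $x$, misses mass at most $e^{-x^2/2}$. This gives (a).

For (b), expand by the binomial formula. Use the supremum bound on $\tilde Y$ in the terms of degree three and two in $f$, and the $H^{-1}$ bounds in the other two. ∎

Write $\|F\|_{(k)}=(E|F|^k)^{1/k}$. We have $\|\rho\|_{(k)}\le C\sqrt k$, and $\|\rho\|_{(k)}\le(1+o(1))\sqrt{k/e}$ as $k\to\infty$. The two lemmas therefore give the following.

**Corollary 2.3.** *For all $k\ge1$, $\|V\|_{(k)}\le Ck^2+K\kappa k$. For fixed $\delta>0$, uniformly in $k\ge\delta n$, $\|V\|_{(k)}\le(1+o(1))k^2/(Ae^2)$.*

## 3. Expanding about the instantons

Consider the overlap $\Theta(z)=\langle X,q_z\rangle$, a smooth Gaussian field on $\mathcal M$. Its gradient at $o$ is $(\langle X,e_\alpha\rangle)_\alpha$, so conditioning the gradient to vanish turns $X$ into $\xi$. Call a functional *invariant* if it is unchanged by translations and by $O(N)$.

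The next statement is a multidimensional form of [9, Lemma 3.1]. There all zeros of the gradient are weighted; here we select the global maximum. The proof is in the appendix.

**Lemma 3.1.** *For invariant measurable $\Psi\ge0$,*
$$E\,\Psi=\frac{L^d|S^{N-1}|}{\prod_\alpha\sqrt{2\pi}\,\|e_\alpha\|}\;E\Bigl[\Psi\,|\det\nabla^2\Theta(o)|\,1_{\{\Theta(o)=\max\Theta\}}\Bigm|\nabla\Theta(o)=0\Bigr].$$

Apply this to $\Psi V_+^n$ and shift $\xi$ by $tq\in H_0$. The Cameron–Martin formula gives
$$E[\Psi V_+^n]=\mathcal N_n\,E\bigl[\Psi(tq+\xi)\,\mathcal J(\xi)\,w(\xi);\ \Omega\bigr].\tag{3.1}$$
Here $\Omega$ is the event that $o$ maximizes the overlap of $tq+\xi$, and
$$\mathcal N_n=L^d|S^{N-1}|\Bigl(\frac{n^2}A\Bigr)^ne^{-t^2\|q\|^2/2}\prod_\alpha\frac{t\|e_\alpha\|}{\sqrt{2\pi}},\qquad w(\xi)=\Bigl(\frac{V(tq+\xi)}{At^4}\Bigr)_+^n e^{-t\langle q,\xi\rangle}.$$
The factor $\mathcal J$ is $|\det\nabla^2\Theta(o)|/\prod_\alpha t\|e_\alpha\|^2$, evaluated at $tq+\xi$.

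Let $\rho=\rho(\xi)$ be as in Lemma 2.2. The overlap of $tq+\xi$ is
$$t\|q\|^2-\tfrac t2\|q_z-q\|^2+\langle\xi,q_z\rangle .$$
The last term has zero gradient at $o$ and is $O(K(1+\rho))$ in $C^2$. Also $\|q_z-q\|^2\ge c\min(1,\operatorname{dist}(z,o)^2)$. It follows that
$$\mathcal J=1+O\bigl(K(1+\rho)^\nu/t\bigr),\quad\text{and }\Omega\text{ holds when }\rho\text{ is at most a fixed power of }\log n.\tag{3.2}$$

Let $\rho_0$ be a large power of $\log n$, to be chosen in Section 5. Let $\mathcal G$ be the set of translates and $O(N)$ rotations of the fields $tq+\xi$ with $\rho(\xi)\le\rho_0$.

**Theorem 3.2.** *As $n\to\infty$,*
$$\frac{M_n}{n!\,L^d}=c_*A^{-n}\,\Gamma(n+\nu/2)\,(1+o(1)),\qquad E\bigl[|V|^n;\mathcal G^c\bigr]=O(n^{-\infty})M_n .$$

This is proved in Section 5. We record the form in which its second part will be used.

**Corollary 3.3.** *Let $k\ge0$ be fixed, and let $F$ be a polynomial in $X$ of bounded degree with $\|F\|_{(2)}\le n^C$. Then*
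$$E\bigl[|F|\,|V|^{n-k};\mathcal G^c\bigr]=O(n^{-\infty})M_n .$$
*On $\mathcal G$, with $(a,\theta)$ the maximizer of $\Theta$ and $\|\psi\|_{C^1}\le C$,*
$$\|\phi-t\theta\tilde q(\cdot-a)\|_\infty\le K\sqrt\kappa,\qquad V=(1+o(1))\,n^2/A,\qquad|V_\psi|\le Kn^2,$$
*and $|V_\psi|\le K\kappa$ if $\psi$ vanishes within distance $\ell+1$ of $a$. Under the weight $V^n1_{\mathcal G}$ the point $(a,\theta)$ is uniformly distributed.*

**Proof.** By Hölder's inequality the expectation is at most
$$\|FV\|_{(n)}\,E[|V|^n;\mathcal G^c]^{1-(k+1)/n}.$$
Hypercontractivity, $\|F\|_{(p)}\le(p-1)^{\deg F/2}\|F\|_{(2)}$, bounds the first factor by a power of $n$. The bounds on $\mathcal G$ follow from (2.4) and $\|\tilde h\|_\infty\le C\sqrt\kappa\|h\|$. Uniformity follows from invariance. ∎

## 4. The Hessian and the Gaussian correction

The quadratic part of $\log w$ will turn out to be
$$\mathcal B(\xi)=\frac12\int\tilde q^2:\!3\tilde\xi_1^2+\sum_{a\ge2}\tilde\xi_a^2\!:-\frac{\langle q,\xi\rangle^2}{2A}.$$
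The associated form on $H$ is
$$B(h)=\int\tilde q^2\Bigl(3\tilde h_1^2+\sum_{a\ge2}\tilde h_a^2\Bigr)-\frac{\langle q,h\rangle^2}A .$$

**Proposition 4.1.** *There is $c>0$ such that $B(h)\le(1-c)\|h\|^2$ on $H_0$ for large $n$. Moreover $Ee^{\mathcal B(\xi)}\to(D_LD_T^{N-1})^{-1/2}$.*

**Proof.** Let $\mathcal K$ be the operator on scalar $H^1(\mathbb T)$ with form $\int\tilde q^2\tilde f^2$. Its nonzero eigenvalues are those of the kernel $\tilde q(x)G_<^{\rm per}(x-y)\tilde q(y)$. Regarded as a compactly supported function on $\mathbb R^{2d}$, this kernel converges in $L^2$ to that of $QGQ$. So the eigenvalues converge, in the square-summable sense, to the eigenvalues $\lambda$ of $QGQ$.

The equation for $Q$ and its derivative give $\mathcal Kq=q+o(1)$ and $\mathcal K\partial_iq=\frac13\partial_iq+o(1)$ in $H^1$. A perturbation of Hilbert–Schmidt norm $o(1)$ makes these exact eigenvectors. By (Q2), the eigenvalues of $B$ on $H_0$ therefore converge, in the same sense, to the following list:

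- $3-4=-1$, in the direction of $q$;
- the numbers $3\lambda$ with $\lambda<1/3$;
- $N-1$ copies of the numbers $\lambda<1$.

This proves the first claim. It also gives $\det_2(1-B|_{H_0})\to e^{-4-\nu}D_LD_T^{N-1}$, because
$$D_L=2e^{3+d}\prod_{\lambda<1/3}(1-3\lambda)e^{3\lambda},\qquad D_T=e\prod_{\lambda<1}(1-\lambda)e^\lambda .$$

By diagonalization, $Ee^{\mathcal B}=e^{E\mathcal B}\det_2(1-B|_{H_0})^{-1/2}$. The Wick product in $\mathcal B$ is centered for $X$ rather than for $\xi$, so
$$E\mathcal B(\xi)=-\frac12\sum_\alpha\frac{B(e_\alpha)}{\|e_\alpha\|^2}-\frac{\|q\|^2}{2A}\to-\frac\nu2-2 .$$
The powers of $e$ cancel. ∎

## 5. The main error estimate

**Proposition 5.1.** *There is $c>0$ such that $\log w(\xi)\le(\frac12-c)\rho^2+K$ on $\Omega$. The same bound holds everywhere for $\mathcal B(\xi)$.*

**Proof.** Write $\xi=Y+h$ with $Y$ tame, $h\in H_0$ and $\|h\|=\rho$. Tameness gives $\mathcal B(\xi)\le\frac12B(h)+K(1+\rho)$, so the claim for $\mathcal B$ follows from Proposition 4.1. For $w$, put $f=q+h/t$ and fix a small $\delta>0$.

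*The case $\rho\le\delta t$.* We claim that
$$t^{-2}\bigl(V(tq+\xi)-P(tf)\bigr)=t\langle q,Y\rangle+\mathcal E,\qquad|\mathcal E|\le K(1+\rho)+o(1)\rho^2.\tag{5.1}$$
Expand the left side, suppressing indices and numerical factors.

- The term $t\int\tilde q^3\tilde Y$ equals $t\langle q,Y\rangle+O(tK\kappa^{-2})$ by (2.3).
- The terms $\int\tilde q^2\tilde h\tilde Y$, $\int\tilde q^2\!:\!\tilde Y^2\!:$ and $t^{-1}\int\tilde q\tilde h\!:\!\tilde Y^2\!:$ are at most $K(1+\rho)$, by the $H^{-1}$ bounds.
- The terms $t^{-1}\int\tilde q\tilde h^2\tilde Y$, $t^{-2}\int\tilde h^3\tilde Y$ and $t^{-2}\int\tilde h^2\!:\!\tilde Y^2\!:$ are at most $K\sqrt{\kappa/n}\,\rho^2$, by the supremum bound.
- The terms of degree three and four in $Y$ are at most $K\sqrt{\kappa/n}$.

This proves (5.1). Next let $\Pi=P(f)/A$. By (2.3) and Taylor's formula, $\Pi=1+O(\kappa^{-2}+\rho/t)$ and
$$n\log\Pi=t\langle q,h\rangle+\tfrac12B(h)+O(n\kappa^{-2}+\delta\rho^2).$$
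Since $At^2=n$, concavity of the logarithm gives
$$\log w\le n\log\Pi+\frac{t\langle q,Y\rangle+\mathcal E}{\Pi}-t\langle q,\xi\rangle\le\tfrac12B(h)+(C\delta+o(1))\rho^2+K(1+\rho).$$
For small $\delta$, Proposition 4.1 yields the claim.

*The case $\rho>\delta t$.* On $\Omega$ we have $\langle f,q\rangle\ge\langle f,q_z\rangle-K/t$ for all $z$. Hence $\min_z\|f-q_z\|\ge\delta/2$, and Lemma 2.1 gives $I(f)\ge2A+c$. By (2.4),
$$\frac{\log w-\rho^2/2}{t^2}\le A\log\Bigl(\frac{P(f)}A+o(1)(1+\|f\|^3)\Bigr)-\frac12\|f\|^2+2A+o(1).$$
If $\|f\|$ exceeds a large constant, the right side is at most $-\|f\|^2/4$. Otherwise it is at most $-c/2$, by the bound on $I(f)$. In both cases it is at most $-c'\rho^2/t^2$ for some $c'>0$. ∎

**Proof of Theorem 3.2.** By Proposition 5.1, (3.2) and the Gaussian tail of $\rho$, we can choose $\rho_0$ so that
$$E[\mathcal Jw;\ \Omega,\ \rho>\rho_0]+E[e^{\mathcal B};\ \rho>\rho_0]=O(n^{-\infty}).\tag{5.2}$$

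On $\{\rho\le\rho_0\}$, write $V(tq+\xi)/At^4=1+U/n$ and expand $U$ in Wick powers of $\xi$. The constant term is $O(n\kappa^{-2})$ and the linear term is $t\langle q,\xi\rangle+o(1)$. The quadratic term is the integral term of $\mathcal B$, which is $O(K)$. The cubic term is $O(K\sqrt{\kappa/n})$ and the quartic term is $O(K\kappa/n)$. Since $|U|\le Kt$,
$$\log w=U-\frac{U^2}{2n}-t\langle q,\xi\rangle+o(1)=\mathcal B(\xi)+o(1)$$
uniformly on this set.

Now (3.1), (3.2), (5.2) and Proposition 4.1 give
$$EV_+^n=\mathcal N_n(D_LD_T^{N-1})^{-1/2}(1+o(1)),\qquad E[V_+^n;\mathcal G^c]=O(n^{-\infty})\,\mathcal N_n .$$
By (2.2), negative values of $V$ contribute at most $(K\kappa^2)^n$, which is negligible against $\mathcal N_n\ge(cn^2)^n$. Stirling's formula and $\|q\|^2/2\pi A\to2/\pi$ produce the constant (1.2). ∎

## 6. Removing the cutoffs

Fix $r\ge0$, and put
$$T_r=\frac{t^{2r}M_n}{n!\,L^d},\qquad\Phi_\psi=\int_{\mathbb T}\psi\phi_1,\qquad\Phi=\Phi_1 .$$
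For $r=0$ read $S_{n,0}=a_n$ and $\mathcal S_0=1$, and omit the integral over $y$. Corollary 3.3 gives
$$E[\Phi^{2r}|V|^n]\le Ct^{2r}M_n .\tag{6.1}$$

A *configuration* is a graph together with positions of its vertices, modulo translation. Nonnegative kernels on the lines define a measure on configurations, with the weight in (1.1).

For a connected graph, the projection to $\mathbb T$ of such a measure on $\mathbb R^d$ is dominated by the measure built from the periodized kernels. Indeed, each lift of the vertices gives a different term in the product of the periodizations. We call this *folding*.

Choose a partition of unity on $\mathbb T$ by $O(L^d)$ functions $\psi\ge0$, bounded in $C^1$, with supports of diameter at most one. Call two of them *remote* if their supports are at least $3\ell$ apart. Among mutually remote functions, at most one has support within $\ell+1$ of the point $a$ in Corollary 3.3.

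### 6.1 Infinite volume

Let $S^<_{n,r}$ be (1.1) with $G_<$ on every line and no renormalization.

**Proposition 6.1.** $\displaystyle\int|S_{n,r}^<-T_r\mathcal S_r|\,dy\le Kn^{-1/6}T_r$.

**Proof.** Let $\tau$ be the measure on all torus configurations, connected or not, with kernel $G_<^{\rm per}$. By Wick's theorem its marginal in the external vertices is $E[\prod_j\phi_1(y_j)V^n]/n!$ for $r\ge1$. By Corollary 3.3 this equals $T_r(\mathcal S_r(y)+O(K\sqrt{\kappa/n}))$, uniformly for $y_j\in[-L/2,L/2]^d$. For $r=0$ the mass of $\tau$ is $T_0$.

Let $\mathcal C$ be the set of connected configurations with every vertex within $4\ell$ of $x_1$. We show that
$$\tau(\mathcal C^c)\le Kn^{-1/6}T_r.\tag{6.2}$$

*Distant vertices.* Configurations with a vertex farther than $4\ell$ from $x_1$ have mass at most
$$\frac1{n!L^d}\sum_{\psi,\psi'\text{ remote}}\Bigl(n\,E[\Phi^{2r}V_\psi V_{\psi'}V^{n-2}]+2r\,E[\Phi^{2r-1}\Phi_\psi V_{\psi'}V^{n-1}]\Bigr).$$
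By Corollary 3.3 this is at most $K(\kappa/n+\sqrt{\kappa/n})T_r$.

*Disconnected graphs.* Such a graph has a component with $j\le n/2$ internal and $2i$ external vertices, where $(i,j)\ne(0,0)$. For given $i,j$ the mass is at most
$$\frac C{n!L^d}\binom nj\,E[\Phi^{2i}|V|^j]\;E[\Phi^{2r-2i}|V|^{n-j}].\tag{6.3}$$
The first expectation is at most $K^i(Cj^2+K\kappa j)^j$, by Cauchy–Schwarz and Corollary 2.3. The second is at most $Ct^{2r-2i}M_n(C/n^2)^j$, by Hölder's inequality, (6.1) and $M_n\ge(cn^2)^n$. So (6.3) is bounded by
$$C(K/n)^i\,(Cj/n+K\kappa/n)^j\,T_r .$$
For small $\delta$, the sum over $j\le\delta n$ is $O(K\kappa/n)T_r$. For $\delta n<j\le n/2$, the second part of Corollary 2.3 bounds (6.3) by $e^{o(n)}\binom nj^{-1}T_r$. This proves (6.2).

Now let $\tau_\infty$ be the measure on connected configurations in $\mathbb R^d$ with kernel $G_<$. On $\mathcal C$ the two configuration spaces coincide, and $G_<^{\rm per}/G_<=1+O(e^{-L/2})$ on each line. So $\tau$ and $\tau_\infty$ agree there up to a factor $1+O(n^{-\infty})$. By folding, the total mass of $\tau_\infty$ is at most that of $\tau$. Hence (6.2) holds for $\tau_\infty$ too, and the proposition follows on taking marginals. ∎

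### 6.2 Short lines and renormalization

Suppose first that $d=3$. Distinct triple lines share no vertex. The closed ring of triple lines occurs only for $r=0$ and contributes $O(C^n)$, which we discard. In every other connected graph the triple lines lie in maximal chains. A chain of $k$ of them acts as a single line with kernel $G*(R*G)^{*k}$.

**Lemma 6.2.** *For $d=3$ and $k\ge1$,*
$$|G*(R*G)^{*k}|\le C_1^k\,G^{*(k+1)}\le C_2^k\,G_<*(G_<^3*G_<)^{*k}.$$

**Proof.** With $G_\lambda(x)=e^{-\lambda|x|}/4\pi|x|$ we have $G^3=(4\pi)^{-2}\int_3^\infty(\lambda-3)G_\lambda\,d\lambda$. Taking Fourier transforms gives $R*G=\mu_1G-F$, where $\mu_1$ is a constant and
$$F=\frac1{16\pi^2}\int_3^\infty\frac{\lambda-3}{\lambda^2-1}\,G_\lambda\,d\lambda\ge0 .$$
Now $G*G=e^{-|x|}/8\pi$, while
$$G_\lambda*G=\frac{G-G_\lambda}{\lambda^2-1}\le \frac{e^{-|x|}}{4\pi\lambda}.$$
Thus $|R*G|*G\le C_1G*G$, and the first inequality follows by induction.

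The function $f=G^{*(k+1)}$ inherits from $G*G$ the property $f(x-y)\ge e^{-|y|}f(x)$. The last chain in the lemma equals $f*J*J*(G_<^3*J*J)^{*k}$. Each of the $k+1$ kernels convolved with $f$ has integral at least $c$ against $e^{-|y|}$. The second inequality follows. ∎

Return to $d\in\{2,3\}$. A *decorated graph* is a connected graph in which each line is declared low, with kernel $G_<$, or high, with kernel $G_>$. For $d=3$ we require all lines at the vertices of a triple line to be low, and we give each triple line an extra factor $C_2+1$. Let $\mu^*$ be the resulting positive measure.

The *clusters* of a decorated graph are the connected components formed by high lines between internal vertices and, for $d=3$, the triple lines. They are disjoint, and each has at least two vertices.

By Lemma 6.2, $\int|S_{n,r}-S^<_{n,r}|\,dy$ is bounded by the $\mu^*$-mass of the graphs having a cluster or a high external line. Changing an external line from low to high multiplies the mass by $\int G_>/\int G_<=O(\kappa^{-2})$. So in estimates about internal vertices we may take the external lines to be low.

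**Proposition 6.3.** *Decorated graphs with exactly $j$ vertices in clusters have $\mu^*$-mass at most $C(Cn^{-1/6})^jT_r$. Consequently*
$$\int|S_{n,r}-S^<_{n,r}|\,dy\le Cn^{-1/3}T_r .$$

**Proof.** Fold onto $\mathbb T$. For a cluster on $m$ labeled vertices, integrate its kernels against the product of the fields $\phi_a(x_i)$ on its unused legs. Let $W_m(\phi)$ be the sum of these integrals over the clusters that can occur, divided by $4^mm!$. Define $P_j$ by
$$\sum_jP_jz^j=\exp\sum_{m=2}^nW_mz^m .$$
By Wick's theorem, the mass in question is at most
$$\frac{C}{(n-j)!\,L^d}\,E[\Phi^{2r}P_jV^{n-j}].\tag{6.4}$$
The expectation contains additional pairings, all of nonnegative weight.

*Step 1: the integral of a high cluster.* Let the cluster have $m$ vertices, $l$ lines and $2b$ unused legs. Then $b=2m-l$ and $0\le b\le m+1$.

A subgraph of the cluster on $v\ge2$ vertices has at most $\chi(v-1)$ lines, where $\chi=3$ for $d=2$ and $\chi=8/3$ for $d=3$. For $v\ge4$ this holds because it has at most $2v$ lines. For $v=3$ it has at most five, since the whole graph is connected. For $v=2$ it has at most three, and at most two when $d=3$.

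Let $r_e\le1$ be $\kappa$ times the length of the line $e$, and let $\mathcal T$ be a minimal spanning tree. For every $x$, the lines of $\mathcal T$ with $r_e\le x$ form a spanning forest of all lines with $r_e\le x$. Hence
$$\#\{e:r_e\le x\}\le\chi\,\#\{e\in\mathcal T:r_e\le x\}.$$
Integrating against $dx/x$ over $(0,1)$ gives $\prod_er_e^{-1}\le\prod_{e\in\mathcal T}r_e^{-\chi}$. This is the usual power counting by Hepp sectors. There are at most $4^m$ spanning trees, and $\sigma\chi<d$. So by (2.1) the integral of the cluster, with one vertex fixed, is at most
$$C^m\kappa^{(d-2)l-d(m-1)}\le C^m\kappa^{3-m-b}.$$
For $d=2$ the last inequality uses $l\ge m-1$.

*Step 2: the sum over clusters.* The product of the $2b$ fields is bounded in absolute value by the average of the corresponding $|\phi(x_i)|^{2b}$. There are at most $C^mm^l$ clusters with $l$ lines. By translation invariance, the high clusters contribute to $|W_m|$ at most
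$$C^m\sum_{b=0}^{m+1}m^{m-b}\kappa^{3-m-b}\int_{\mathbb T}|\phi|^{2b}.\tag{6.5}$$
Put
$$s=n+\|\phi\|_{L^2}^2+\|\phi\|_{L^6}^2+\|\phi\|_\infty^2/\kappa .$$
Then $\int|\phi|^{2b}\le s^b\kappa^{(b-3)_+}$ for $b\ge1$. Also $s^b\le n^{b-m}(s^2/n)^m$, since $s\ge n$ and $b\le2m$. As $m\le n$, each term of (6.5) with $b\ge3$ is at most
$$(m/n)^{m-b}\kappa^{-m}(s^2/n)^m\le n\kappa^{-m}(s^2/n)^m .$$
The terms with $b\le2$ obey the same bound with an extra factor $m^3$, because $L^d\kappa\le n$. Moreover $n\kappa^{-m}\le n^{-m/6}$ for $m\ge2$.

A triple line contributes at most $C\int(G_<^{\rm per})^3\int|\phi|^2\le Cs\log n$ to $|W_2|$. Altogether $|W_m|\le(Cn^{-1/6}s^2/n)^m$, and therefore
$$|P_j|\le(Cn^{-1/6}s^2/n)^j.\tag{6.6}$$

*Step 3: the expectation.* Lemma 2.2 and the Sobolev inequality give $s\le C(n+\rho(X)^2)$. Hence $E[\Phi^{2r}s^{2n}]\le(Cn^2)^n\le C^nM_n$. By Hölder's inequality and (6.1),
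$$E[\Phi^{2r}s^{2j}|V|^{n-j}]\le E[\Phi^{2r}s^{2n}]^{j/n}\,E[\Phi^{2r}|V|^n]^{1-j/n}\le C^{j+1}t^{2r}M_n .$$
Insert this and (6.6) in (6.4), and use $n!/(n-j)!\le n^j$. The first claim follows. The second is obtained by summing over $j\ge2$. ∎

### 6.3 Widely spread graphs

**Proposition 6.4.** *For $r\ge1$ and every fixed $p$,*
$$\int_{|y|>L}|y|^p|S_{n,r}(y)|\,dy=O(n^{-\infty})T_r .$$

**Proof.** Let $\mu$ be the measure on connected configurations with kernel $G$ on all lines, where for $d=3$ each triple line is shrunk to a point of weight $C_1$. By Lemma 6.2 its external marginal dominates $|S_{n,r}|$. Its marginal in the vertices outside triple lines is dominated by that of $\mu^*$. In particular its mass is at most $CT_r$.

The kernel $G$ is a mixture of centered isotropic Gaussians. So in a given graph, the displacement $x$ along a given line has density $G(x)f(x)$, where $f$ is constant or again such a mixture. Since $f$ is radially nonincreasing, $|x|$ is stochastically smaller than under the probability density $G$. It follows that
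$$\mu(\text{some line is longer than }\lambda)\le Cne^{-\lambda/2}T_r .$$
This disposes of the region $|y|>n^2$ and of all configurations with a line longer than $\ell$. It remains to show that the other configurations with $|y|>L$ have mass $O(n^{-\infty})T_r$.

Fix $k$. By Proposition 6.3, graphs with at least $k$ shrunken triple lines have mass $O(n^{-k/6})T_r$. In any other graph, follow a path from $y_1$ to an external vertex beyond distance $L$. Successive unshrunken vertices on it are at most $k\ell$ apart. Since $L/\ell\to\infty$, the path contains $2k$ such internal vertices in $|x|\le L/4$ at mutual distances at least $4\ell$. These distances are preserved by folding.

Pass to $\mu^*$. Graphs with at least $k$ vertices in clusters again have mass $O(n^{-k/6})T_r$. In the others, $k$ of the separated vertices lie outside all clusters. As in (6.4), their mass is at most
$$\sum_{j<k}\ \sum_{\psi_1,\dots,\psi_k\text{ mutually remote}}\frac{C}{(n-j-k)!\,L^d}\,E\bigl[\Phi^{2r}P_jV_{\psi_1}\cdots V_{\psi_k}V^{n-j-k}\bigr].$$
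On $\mathcal G$ we have $s\le Cn$, so $|P_j|\le(Cn)^j$. There we also have $|V_{\psi_1}\cdots V_{\psi_k}|\le Kn^2\kappa^{k-1}$. Corollary 3.3 bounds the sum by $Kn(\kappa/n)^{k-1}T_r$. Since $k$ is arbitrary, the proposition follows. ∎

## 7. Final asymptotics

**Proof of Theorem 1.1.** Propositions 6.1 and 6.3 give
$$\int|S_{n,r}/T_r-\mathcal S_r|\,dy\le Kn^{-1/6}.$$
On $|y|\le L$ the weight $(1+|y|)^k$ costs only a power of $\log n$. On $|y|>L$ use Proposition 6.4 and the exponential decay of $\mathcal S_r$. Finally, Theorem 3.2 and $t^2=n/A$ give
$$T_r=c_*A^{-n-r}\,\Gamma(n+r+\nu/2)\,(1+o(1)).\qquad∎$$

For Theorem 1.2 we need rules for composing divergent series. They are variants of results in [2, 5] and are proved in the appendix. For a sequence $\omega_n=A^{-n}\Gamma(n+b)$ with $b>0$, write $f\simeq\alpha\omega_n$ if the $n$-th coefficient of $f$ is $(\alpha+o(1))\omega_n$.

**Lemma 7.1.** *(a) If $f_i\simeq\alpha_i\omega_n$ and $F$ is analytic at the point $(f_i(0))_i$, then $F(f_1,\dots,f_k)\simeq(\sum_i\alpha_i\partial_iF)\,\omega_n$, with the derivatives taken at that point.*

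*(b) Let $y(x)=x+\gamma x^2+\cdots\simeq\alpha\omega_n$ and $h(x)\simeq\alpha'\omega_n$. Then, as a series in $y$,*
$$h(x(y))\simeq e^{-\gamma A}\bigl(\alpha'-\alpha h'(0)\bigr)\omega_n .$$

**Proof of Theorem 1.2.** Put $x=-g$, $y=-g_R$, $v=-u$ and $\omega_n=A^{-n}\Gamma(n+2+\nu/2)$. As series in $x$, Theorem 1.1 gives
$$\hat S_4(0)\simeq6\alpha\,\omega_n,\qquad\alpha=\frac{c_*(\int Q)^4}{2N(N+2)A^2},\qquad\hat S_2(p)\simeq\frac{c_*}{NA}\,\hat Q(p)^2\,\frac{\omega_n}n .$$
The last relation may be differentiated in $p^2$ at $p=0$.

By Wick ordering, $m_R$ and $Z$ are $1+O(x^2)$. The one-loop graphs give $y=x+\gamma x^2+\cdots$ with $\gamma$ as in the theorem. Part (a), applied to $y/x$ and $v/x$, shows that $y\simeq\alpha\omega_n$ and that $v$ has coefficients $o(\omega_n)$.

By (b), $v(y)\simeq-\alpha e^{-\gamma A}\omega_n$. Now $\beta=(4-d)\,v(y)/v'(y)$. Applying (a) to $(v/y)/v'$ gives
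$$\beta\simeq(4-d)\,\alpha e^{-\gamma A}\,n\omega_n$$
as a series in $y$. This is the first formula.

Next, $1/Z$ is the derivative of $1/\hat S_2$ in $p^2$ at $0$. Since $(1+p^2)\hat Q=\widehat{Q^3}$, part (a) gives
$$\log Z\simeq-\alpha'\,\frac{\omega_n}n,\qquad\alpha'=\frac{c_*}{NdA}\int Q\int|z|^2Q(z)^3dz .$$
We have $\eta=-(4-d)\,x(\log Z)'/\bigl(x(\log v)'\bigr)$. The numerator is $O(x^2)$, and the denominator is $1+O(x^2)$ with coefficients $O(\omega_n)$. So $\eta\simeq(4-d)\alpha'\omega_n$ in $x$. As $\eta$ has no linear term, re-expanding in $y$ multiplies this by $e^{-\gamma A}$. ∎

## 8. Appendix

### 8.1 The Rice formula

**Proof of Lemma 3.1.** The field $\Theta$ is smooth, and its gradient is nondegenerate at every point. The Rice formula with weights [1, Theorem 6.4 and Proposition 6.5] states that
$$E\sum_{z:\nabla\Theta(z)=0}F(z,X)=\int_{\mathcal M}p_z\,E\bigl[F(z,X)\,|\det\nabla^2\Theta(z)|\bigm|\nabla\Theta(z)=0\bigr]\,dz$$
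for bounded continuous $F$. Here $p_z$ is the density of $\nabla\Theta(z)$ at $0$. Both sides integrate $F$ against finite measures, so the identity extends to measurable $F\ge0$.

A continuous Gaussian field on a compact metric space, with increments of positive variance between distinct points, almost surely has a unique maximizer [15, Lemma 2.6]. This applies to $\Theta$ because $z\mapsto q_z$ is injective. Take $F=\Psi\,1_{\{\Theta(z)=\max\Theta\}}$. The left side is then $E\Psi$. By invariance, the integrand on the right is constant in $z$, and $p_o=\prod_\alpha(\sqrt{2\pi}\|e_\alpha\|)^{-1}$. ∎

### 8.2 Factorially divergent series

**Proof of Lemma 7.1.** We use two elementary bounds:
$$\omega_{n-j}\le(C/n)^j\omega_n\quad(0\le j\le n),\qquad\sum_{j=i}^{m-i}\omega_j\omega_{m-j}\le C\omega_{m-i}\quad(i=1,2).$$
The second holds because, by log-convexity, every interior term is $O(1/m)$ times an extreme one. By induction, a product of $k$ series that begin at order $i$ and have coefficients $O(\omega_m)$ has $m$-th coefficient at most $C^k\omega_{m-i(k-1)}$.

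For (a), expand $F$ in its Taylor series and take $i=1$. The terms of degree $k\ge2$ contribute at most $\sum_{k\ge2}C^kn^{1-k}\omega_n=O(\omega_n/n)$.

For (b), write $\log(x/y(x))=-\gamma x+f(x)$ and $h'(x)=h'(0)+h''(0)x+h_2(x)$. Both $f$ and $h_2$ begin at order two. By (a), $f\simeq-\alpha\omega_{n+1}$, while $h_2\simeq\alpha'n\omega_{n+1}$. By Lagrange inversion, the coefficient of $y^n$ in $h(x(y))$ is
$$\frac1n\,[x^{n-1}]\;h'(x)\,e^{-n\gamma x}\,e^{nf(x)} .$$

Expand both exponentials. For $m<n$, the $m$-th coefficients of $nf$ and $h_2$ are at most $Cn\omega_{m+1}$. So a term containing $(-n\gamma x)^j/j!$ and $k\ge1$ factors from among $nf$ and $h_2$ contributes at most $C^{j+k}n^{1-k}\omega_n/j!$. A factor $h''(0)x$ gains a further $O(1/n)$, and the terms with $k=0$ total $O(C^n)$.

Only the terms with $k=1$ and no factor $h''(0)x$ survive. Since $\omega_{n-j}/\omega_n\sim(A/n)^j$ for fixed $j$, dominated convergence shows that their sum, divided by $\omega_n$, tends to
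$$\bigl(\alpha'-\alpha h'(0)\bigr)\sum_{j\ge0}\frac{(-\gamma A)^j}{j!}.\qquad∎$$
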